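\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\def\dC{{\mathbb C}} \def\dR{{\mathbb R}} \def\dN{{\mathbb N}} \def\E{{\mathbb E}}
\def\cF{{\mathcal F}} \def\cQ{{\mathcal Q}}
\def\dom{{\rm dom\,}} \def\RE{{\rm Re\,}} \def\IM{{\rm Im\,}}
\def\tr{{\rm tr\,}} \def\Div{{\rm div\,}} \def\op{{\rm op}}
\def\half{{\frac12}} \def\f{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[A dimension-free Kato theorem]{The Kato square root problem\\ in infinitely many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Kato square root estimate for $-\Div A\nabla$ in $\dR^n$ with a constant independent of $n$, provided that the complex measurable elliptic matrix $A$ is the sum of a constant matrix, a bounded scalar function, and a function bounded in the Hilbert--Schmidt norm. The result extends to weights $e^{-V}$ with bounded Hessian of $V$, and it solves the Kato problem for such coefficients on the Wiener space. Some restriction on the anisotropy is necessary.
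\end{abstract}
\maketitle

\section{Introduction}

Let $B$ be the maximal sectorial operator associated with a closed sectorial form $\mathfrak b$ in a complex Hilbert space \cite{Kato}. It has a unique maximal accretive square root, and
\begin{equation}\label{bal}
B^\half u=\frac1\pi\int_0^\infty t^{-\half}B(B+tI)^{-1}u\,dt,\quad u\in\dom B .
\end{equation}
Abstract theory gives the following \cite{Kato1961,Kato1962,Lions}:
\begin{itemize}
\item $\dom B^\gamma=\dom B^{*\gamma}$ for $0<\gamma<\half$;
\item if $\dom\mathfrak b$ is contained in both $\dom B^\half$ and $\dom B^{*\half}$, then
\begin{equation}\label{kato}
\dom B^\half=\dom B^{*\half}=\dom\mathfrak b .
\end{equation}
\end{itemize}
Kato's problem is to decide \textit{for which operators \eqref{kato} holds}. McIntosh \cite{Mc72} showed that it can fail for an orthogonal sum of matrices of growing size. Arlinski\u{\i} \cite{Arl} proved that, for coercive $B$, \eqref{kato} is equivalent to $\|(\RE B^{-\half})^{-1}\IM B^{-\half}\|<1$, and he constructed continuum families of counterexamples.

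The main positive result is due to Auscher, Hofmann, Lacey, McIntosh and Tchamitchian.

\begin{theorem}\label{classic}\cite{AHLMT}
Let $A$ be a bounded measurable, uniformly accretive complex matrix function on $\dR^n$ and let $L=-\Div A\nabla$. Then $\dom L^\half=H^1(\dR^n)$, and $\|L^\half f\|$ is comparable to $\|\nabla f\|$ with constants depending on $n$ and on the ellipticity constants.
\end{theorem}

Theorem \ref{classic} has been extended to Dirac operators \cite{AKM}, to rough domains \cite{BEH,BR}, to weighted manifolds \cite{AMR}, and to Stokes, fractional and kinetic operators \cite{HT,Haardt,Nys}. All these results are finite-dimensional. The proof of Theorem \ref{classic} uses dyadic cubes, sums off-diagonal estimates against the volume growth, and covers the sphere of directions by finitely many cones. Each of these steps depends on $n$. In infinitely many variables the closest work known to us is that of Maas and van Neerven \cite{MvN}, who treat coefficients on a Wiener space that do not depend on the point. To our knowledge no dimension-free estimate was available for measurable coefficients, even for $-\Div a\nabla$ with a complex scalar function $a$.

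In this paper we consider elliptic coefficients
\[
A(x)=A_0+a(x)I+K(x),
\]
where $A_0$ is constant, $a$ is a bounded scalar function, and $K$ is bounded in the Hilbert--Schmidt norm. No regularity, symmetry or smallness is assumed. We prove
\begin{enumerate}
\item[({\bf a})] that the constants in Theorem \ref{classic} can then be chosen independent of $n$, and that a dimension-free estimate holds for every measure $e^{-V}dx$ with bounded $\nabla^2V$, doubling or not (Theorem \ref{main});
\item[({\bf b})] that the square root is a Lipschitz function of the coefficients, again independently of $n$ (Corollary \ref{lip});
\item[({\bf c})] that \eqref{kato} holds for these coefficients on the Wiener space (Theorem \ref{wiener});
\item[({\bf d})] that ({\bf a}) is false if $K$ is only bounded in the operator norm (Proposition \ref{counter}).
\end{enumerate}

Our argument does not use Theorem \ref{classic}, and contains it as a special case. We keep the scheme of a local $Tb$ theorem from \cite{AT,AHLMT}, but replace dyadic cubes by the conditional laws of a point observed with Gaussian noise. This is Eldan's stochastic localization \cite{Eldan}. For each conditional law we solve a cell problem, in the spirit of the coarse-graining method of quantitative homogenization \cite{AKMo}. Three facts remove the dimension. The corrector is a Hilbert--Schmidt operator up to a boundary layer (Lemmas \ref{hs} and \ref{layer}). The errors made in passing from one conditional law to the later ones are square summable (Lemma \ref{noise}). Finally, a trace inequality replaces the covering by cones (Lemma \ref{riccati}).

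{\bf Notations.} Inner products $(\cdot,\cdot)$ are linear in the first argument, and $p\cdot q=\sum p_iq_i$. For a vector, $|\cdot|$ is its norm. For an operator $T$, $|T|$ is the \emph{Hilbert--Schmidt} norm and $\|T\|_\op$ is the operator norm. We write $X\lesssim Y$ if $X\le CY$ with $C$ depending only on the numbers $\lambda,\Lambda$ in \eqref{ell}. In particular, $C$ never depends on $n$.

\section{Elliptic operators and quadratic estimates}

Let $V\in C^\infty(\dR^n)$ be real, $\|\nabla^2V(x)\|_\op\le\kappa$ for all $x$, and $\mu=e^{-V}dx$. The Lebesgue measure corresponds to $\kappa=0$ and the standard Gaussian measure to $\kappa=1$. We denote by $\|\cdot\|$ the norm of $L^2(\mu)$ and by $H^1(\mu)$ the space of $f\in L^2(\mu)$ with $\nabla f\in L^2(\mu)^n$. The space $C_c^\infty$ is dense in $H^1(\mu)$.

Let $A=A_0+aI+K$ be a measurable complex $n\times n$ matrix function, with $A_0$ constant and $a$ scalar, such that for all $x$ and all $h\in\dC^n$
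\begin{equation}\label{ell}
\RE(A(x)h,h)\ge\lambda|h|^2,\qquad \|A_0\|_\op+|a(x)|+|K(x)|\le\Lambda ,
\end{equation}
where $\lambda>0$. Let $L=L_A$ be the maximal sectorial operator in $L^2(\mu)$ associated with the form
\[
\mathfrak a[f,g]=\int(A\nabla f,\nabla g)\,d\mu,\quad f,g\in H^1(\mu).
\]
Thus $L=\delta A\nabla$, where $\delta F=\nabla V\cdot F-\Div F$. The matrix $A^*$ also satisfies \eqref{ell}, and $L^*=L_{A^*}$.

For a maximal accretive operator $B$ put
\[
\cQ_B(f)=\int_0^\infty\|f-(I+sB)^{-1}f\|^2\,\frac{ds}{s^2}.
\]
By von Neumann's inequality and McIntosh's theorem \cite{Mc86}, \cite[Chapter 7]{Haase}, there is an absolute constant $C$ such that
\begin{equation}\label{mc}
C^{-1}\|B^\half f\|^2\le\cQ_B(f)\le C\|B^\half f\|^2,\quad f\in\dom B^\half .
\end{equation}
The next reduction is standard.

\begin{lemma}\label{red}
Suppose that
\begin{equation}\label{qe}
\cQ_L(f)+\cQ_{L^*}(f)\lesssim\|\nabla f\|^2+\kappa\|f\|^2,\quad f\in H^1(\mu).
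\end{equation}
Then $\dom L^\half=\dom L^{*\half}=H^1(\mu)$, and $\|L^\half f\|^2+\kappa\|f\|^2$ is comparable to $\|\nabla f\|^2+\kappa\|f\|^2$ with constants depending only on $\lambda,\Lambda$.
\end{lemma}
\begin{proof}
The set $\dom L$ is a core of $\mathfrak a$ and of $L^\half$ \cite{Kato}. Hence \eqref{mc} and \eqref{qe} give $H^1(\mu)\subseteq\dom L^\half$ and the upper bound for $\|L^\half f\|$. The same applies to $L^*$. For $f\in\dom L$ it follows that
\[
\lambda\|\nabla f\|^2\le\RE(L^\half f,L^{*\half}f)\lesssim\|L^\half f\|\,(\|\nabla f\|+\kappa^\half\|f\|).
\]
This gives the lower bound and the reverse inclusion.
\end{proof}

\section{Martingales generated by Gaussian observations}

Fix $s_0>0$ with $2\kappa s_0\le1$. Put $s_k=4^{-k}s_0$, $\theta_0=s_0^{-1}$ and $\theta_k=s_k^{-1}-s_{k-1}^{-1}$ for $k\ge1$. Let $g_0,g_1,\dots$ be independent centered Gaussian vectors in $\dR^n$ with covariances $\theta_kI$. We work on the product of $(\dR^n,\mu)$ with their probability space. The first coordinate is denoted by $x$ and the integral by $\E$. Set
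\[
o_k=\theta_kx-g_k,\qquad\cF_k=\sigma(o_0,\dots,o_k),\qquad\xi_k=\sum_{j\le k}g_j=\frac{x}{s_k}-\sum_{j\le k}o_j .
\]
By Bayes' formula, the conditional law $\mu_k$ of $x$ given $\cF_k$ has density proportional to $e^{-V_k}$, where $V_k(x)=V(x)+\sum_{j\le k}|\theta_jx-o_j|^2/(2\theta_j)$. We have
\begin{equation}\label{hess}
\nabla V_k=\nabla V+\xi_k,\qquad\frac1{2s_k}I\le\nabla^2V_k\le\frac3{2s_k}I .
\end{equation}
The normalizing integrals are finite even if $\mu$ is infinite, so after conditioning on $\cF_0$ we are on a probability space. We write
\[
\E_k=\E[\,\cdot\,|\cF_k],\qquad d_k=\E_k-\E_{k-1},\qquad\|G\|_k^2=\E_k|G|^2 .
\]

A \emph{$k$-function} is a measurable function of $(x,o_0,\dots,o_k)$. It is always differentiated in $x$ with the $o_j$ frozen. If $\tau\le k$, a $\tau$-function is also a $k$-function, and $\|G\|_\tau^2=\E_\tau\|G\|_k^2$. Since $s_k\sum_{j\le k}o_j\to x$, a square integrable $k$-function satisfies $G-\E_kG=\sum_{j>k}d_jG$. The solutions of the variational problems below depend measurably on the $o_j$, being limits of Galerkin approximations.

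The adjoint of $\nabla$ in $L^2(\mu_k)$ is $\delta_kF=\nabla V_k\cdot F-\Div F$. As distributions in $x$,
\begin{equation}\label{shift}
\delta_kF=\delta F+\xi_k\cdot F=\delta_\tau F+(\xi_k-\xi_\tau)\cdot F,\qquad\tau\le k .
\end{equation}
The vector $\xi_k-\xi_\tau$ is independent of $(x,\cF_\tau)$ and has covariance $(s_k^{-1}-s_\tau^{-1})I$.

We equip $H^1(\mu_k)$ with the norm $\|w\|_{1,k}^2=\|\nabla w\|_k^2+s_k^{-1}\|w\|_k^2$ and put
\[
W_k=\{w\in H^1(\mu_k):\E_kw=0,\ \E_k\nabla w=0\}.
\]
The projection onto $W_k$ along the affine functions is
\[
[w]_k=w-\E_kw-(\E_k\nabla w)\cdot(x-\E_kx).
\]

We recall some consequences of \eqref{hess}; see \cite{BGL}. The operator $\delta_k\nabla$ is essentially selfadjoint on $C_c^\infty$, and
\begin{equation}\label{poin}
\|w-\E_kw\|_k^2\le2s_k\|\nabla w\|_k^2 .
\end{equation}
Bochner's identity $\|\delta_kF\|_k^2=\E_k\big[\sum_{i,j}\partial_iF_j\overline{\partial_jF_i}+(\nabla^2V_kF,F)\big]$ gives
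\begin{equation}\label{boch}
\|\delta_kF\|_k\lesssim\|F\|_{1,k},\qquad\|\nabla^2h\|_k\le\|\delta_k\nabla h\|_k
\end{equation}
for $F\in H^1(\mu_k)^n$ and $h\in C_c^\infty$. For a constant vector $p$ we have $(\delta_kp)w=\delta_k(wp)+p\cdot\nabla w$. Therefore
\begin{equation}\label{mult}
\|(\delta_kp)w\|_k\lesssim|p|\,\|w\|_{1,k},\qquad\|\delta_kp\|_k\lesssim s_k^{-\half}|p| .
\end{equation}

For a $k$-function $G$ with values in a Hilbert space put
\[
\eta_k(G)^2=\sum_{j>k}2^{k-j}\|d_jG\|_k^2 .
\]
If $G$ is a $\tau$-function, then by orthogonality
\begin{equation}\label{etasum}
\sum_{k\ge\tau}\E_\tau\eta_k(G)^2\le\|G\|_\tau^2 .
\end{equation}

\begin{lemma}\label{neg}
For $k$-functions $G\in L^2(\mu_k)$ and $w\in H^1(\mu_k)$, which may be vector-valued in \eqref{neg1},
\begin{gather}
|\E_k(G-\E_kG,w)|\lesssim s_k^\half\eta_k(G)\|\nabla w\|_k,\label{neg1}\\
\|[w]_k\|_k\lesssim s_k^\half\eta_k(\nabla w).\label{neg2}
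\end{gather}
\end{lemma}
\begin{proof}
For $j>k$, \eqref{poin} at level $j-1$ gives $\|d_jw\|_k^2\le2s_{j-1}\|\nabla w\|_k^2$. Now \eqref{neg1} follows from $\E_k(G-\E_kG,w)=\sum_{j>k}\E_k(d_jG,d_jw)$ and the Cauchy--Schwarz inequality.

For $h\in C_c^\infty$, \eqref{neg1} and \eqref{boch} give
\[
|\E_k([w]_k,\delta_k\nabla h)|=|\E_k(\nabla w-\E_k\nabla w,\nabla h)|\lesssim s_k^\half\eta_k(\nabla w)\|\delta_k\nabla h\|_k .
\]
The functions $\delta_k\nabla h$ are dense among the functions of mean zero. This proves \eqref{neg2}.
\end{proof}

The duality argument for \eqref{neg2} is that of Barthe and Klartag \cite{BK}. The next lemma takes the place of off-diagonal estimates.

\begin{lemma}\label{noise}
Let $F$ be a $\tau$-function with values in $\dC^n$. For $k\ge\tau$ put
\[
\rho_k(F)=\sup\big\{|\E_k((\xi_k-\xi_\tau)\cdot F,w)|:\ w\in W_k,\ \|\nabla w\|_k\le1\big\}.
\]
Then $\sum_{k\ge\tau}\E_\tau\rho_k(F)^2\lesssim\|F\|_\tau^2$.
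\end{lemma}
\begin{proof}
Freeze $o_0,\dots,o_\tau$ and let $N=\delta_\tau\nabla$ act componentwise in $L^2(\mu_\tau)^n$. Fix $k>\tau$ and write $s=s_k$, $c=s_k^{-1}-s_\tau^{-1}$, and $\xi=(\xi^i)=\xi_k-\xi_\tau$. By \eqref{poin} and independence,
\begin{equation}\label{rhocont}
\E_\tau\rho_k(F)^2\le2s\,\E_\tau|\xi\cdot F|^2\le2\|F\|_\tau^2 .
\end{equation}

Let $G\in C_c^\infty(\dR^n)^n$. We have $\xi\cdot G=\delta_kG-\delta_\tau G$, and $\E_k(\delta_kG,w)=\E_k(G-\E_kG,\nabla w)$ for $w\in W_k$. Hence \eqref{poin} gives $\rho_k(G)\lesssim s^\half(\|\nabla G\|_k+\|\delta_\tau G\|_k)$. By \eqref{boch},
\[
\E_\tau\rho_k(G)^2\lesssim s\|\nabla G\|_\tau^2+\frac s{s_\tau}\|G\|_\tau^2 .
\]
Next, \eqref{shift} and $\partial_j\xi^i=c$ for $i=j$, $\partial_j\xi^i=0$ for $i\ne j$, yield
\[
\xi\cdot NG=\delta_k\Big(\sum_i\xi^i\nabla G_i\Big)-R,\qquad R=\sum_{i,j}\xi^i\xi^j\partial_jG_i-c\,\Div G .
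\]
Since $\xi$ is Gaussian and independent of $x$,
\[
\E_\tau\Big|\sum_i\xi^i\nabla G_i\Big|^2=c\|\nabla G\|_\tau^2,\qquad\E_\tau|R|^2\le2c^2\|\nabla G\|_\tau^2 .
\]
So $\E_\tau\rho_k(NG)^2\lesssim(c+sc^2)\|\nabla G\|_\tau^2\lesssim s^{-1}\|\nabla G\|_\tau^2$. Altogether,
\[
\E_\tau\rho_k((I+sN)G)^2\lesssim s\|\nabla G\|_\tau^2+\frac s{s_\tau}\|G\|_\tau^2 .
\]
By \eqref{rhocont} this extends to all $G\in\dom N$. Take $G=(I+s_kN)^{-1}F$ and sum over $k$. The spectral theorem finishes the proof, because $\sum_ks_kt(1+s_kt)^{-2}\lesssim1$ for $t\ge0$.
\end{proof}

An adapted sequence $c_k\ge0$ is a \emph{Carleson sequence} with constant $M$ if $\sum_{k\ge\tau}\E_\tau c_k\le M$ for all $\tau$. In that case every martingale $(p_k)_{k\ge\tau}$ with values in a Hilbert space satisfies
\begin{equation}\label{carl}
\sum_{k\ge\tau}\E_\tau\big[c_k|p_k|^2\big]\le M\,\E_\tau\sup_k|p_k|^2\le4M\sup_k\E_\tau|p_k|^2 .
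\end{equation}
The first inequality is a summation by parts against the increasing sequence $\max_{j\le k}|p_j|^2$, and the second is Doob's inequality.

\begin{lemma}\label{riccati}
Let $\alpha_k$ be bounded, $\cF_k$-measurable, nonnegative $n\times n$ matrices. Suppose that for every $\tau$ there is a matrix martingale $(m_k)_{k\ge\tau}$ with $m_\tau=0$ and
\[
\sup_k\E_\tau|m_k|^2+\sum_{k\ge\tau}\E_\tau\tr\big((I-m_k)^*\alpha_k(I-m_k)\big)\le M .
\]
Then $\tr\alpha_k$ is a Carleson sequence with constant $(1+M)^4$.
\end{lemma}
\begin{proof}
Fix $r\in\dN$ and define by backward recursion
\[
P_{r+1}=I,\qquad Y_k=\E_kP_{k+1}^{-1},\qquad P_k=\alpha_k+Y_k^{-1}.
\]
Then $P_k\ge I$ and $Y_k\le I$. Let $p_k$ be a vector martingale. Take $h=Y_k^{-1}p_k$ in the inequality
\[
(P_{k+1}p_{k+1},p_{k+1})\ge2\RE(p_{k+1},h)-(P_{k+1}^{-1}h,h)
\]
and apply $\E_k$. This gives $(P_kp_k,p_k)\le(\alpha_kp_k,p_k)+\E_k(P_{k+1}p_{k+1},p_{k+1})$.

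We iterate this from $k=\tau$ to $k=r$ for the columns of $I-m_k$ and add. Since $\E_\tau|I-m_{r+1}|^2=n+\E_\tau|m_{r+1}|^2$, the term $n$ cancels and we get $\tr(P_\tau-I)\le M$. Consequently, for all $\tau\le r$,
\[
P_\tau\le(1+M)I,\qquad Y_\tau\ge(1+M)^{-1}I,\qquad\tr(I-P_\tau^{-1})\le M .
\]
Put $b=Y_k^\half\alpha_kY_k^\half$. Then $I+b=Y_k^\half P_kY_k^\half\le(1+M)I$, and therefore
\[
Y_k-P_k^{-1}=Y_k^\half b(I+b)^{-1}Y_k^\half\ge(1+M)^{-1}Y_k\alpha_kY_k .
\]
Hence $\tr\alpha_k\le(1+M)^3\tr(\E_kP_{k+1}^{-1}-P_k^{-1})$. The sum over $\tau\le k\le r$ telescopes under $\E_\tau$ to at most $(1+M)^3\tr(I-P_\tau^{-1})$. Let $r\to\infty$.
\end{proof}

\begin{remark}
Bellman functions built from inverses of positive matrices were used for the vector Carleson embedding theorem in \cite{NPTV,CT}.
\end{remark}

\section{Cell problems and their Carleson estimate}

Let $\ell$ be a bounded antilinear functional on $W_k$. By the Lax--Milgram lemma there is a unique $v=S_k\ell\in W_k$ with
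\[
\E_k(A\nabla v,\nabla w)=\ell(w),\quad w\in W_k .
\]
We shall need only the size of $v$ and its mean flux, so we set
\[
X_k\ell=\big(s_k^{-\half}v,\ \E_k[A\nabla v]\big)\in L^2(\mu_k)\oplus\dC^n .
\]
By \eqref{poin}, $|X_k\ell|+\|v\|_{1,k}\lesssim\|\ell\|$, where the dual norm refers to $\|\cdot\|_{1,k}$.

For $p\in\dC^n$ and $w\in H^1(\mu_k)$ define
\[
\beta^k_p(w)=\E_k\big[a\,(\delta_kp)\,\overline w\big],\qquad
\ell^k_p(w)=\E_k\big((aI+K)p,\nabla w\big)-\beta^k_p(w).
\]
These functionals are bounded by \eqref{mult}. Since $A_0$ is constant,
\begin{equation}\label{split}
\E_k(Ap,\nabla w)=\ell_p^k(w)+\beta_p^k(w),\quad w\in W_k .
\end{equation}
Under the pairing given by $\mu_k$, the functional $\ell_p^k$ is the distribution $\delta_k(Kp)-\Div(ap)$. Its second term does not depend on $k$. The functional $\beta_p^k$ is the boundary layer created by the weight. We define linear maps $\f_k$, $U_k$, $D_k$ on $\dC^n$ by
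\[
\f_kp=S_k\ell_p^k,\qquad(U_kp,D_kp)=X_k\ell^k_p .
\]

\begin{lemma}\label{hs}
Let $e_1,\dots,e_n$ be the standard basis. Then $\sum_i\|\ell_{e_i}^k\|^2\lesssim1$, the norms being taken on $H^1(\mu_k)$. Consequently
\[
\sum_i\|\f_ke_i\|_{1,k}^2+|U_k|^2+|D_k|^2\lesssim1 .
\]
\end{lemma}
\begin{proof}
For $\mathbf w=(w_1,\dots,w_n)\in H^1(\mu_k)^n$ we have
\[
\sum_i\ell^k_{e_i}(w_i)=\sum_i\E_k(Ke_i,\nabla w_i)-\E_k\big[a\,\overline{\delta_k\mathbf w}\big].
\]
By \eqref{ell} and \eqref{boch} the modulus of this expression is $\lesssim\|\mathbf w\|_{1,k}$.
\end{proof}

\begin{lemma}\label{layer}
For all $p\in\dC^n$ we have $|X_k\beta_p^k|\lesssim\eta_k(a)|p|$.
\end{lemma}
\begin{proof}
After a dilation we may assume that $s_k=1$. By linearity we may take $p$ real with $|p|=1$. Put $\zeta=\delta_kp$. Then $|\nabla\zeta|\le\frac32$ by \eqref{hess}.

Let $h\in L^2(\mu_k)$ and $e\in\dC^n$ satisfy $\E_kh=0$ and $\|h\|_k+|e|\le1$. Let $w\in W_k$ solve the adjoint problem
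\[
\E_k(A\nabla v,\nabla w)=\E_k(v,h)+\E_k(A\nabla v,e),\quad v\in W_k .
\]
Then $\|w\|_{1,k}\lesssim1$, and the choice $v=S_k\beta_p^k$ shows that $(X_k\beta^k_p,(h,e))=\beta_p^k(w)$. Since $\E_k[\zeta\overline w]=(p,\E_k\nabla w)=0$, we have
\[
\beta_p^k(w)=\E_k(a-\E_ka,\zeta w).
\]
In view of \eqref{neg1} and \eqref{mult}, it suffices to prove that $\|\zeta\nabla w\|_k\lesssim1$.

Put $u=w-e\cdot(x-\E_kx)$, so that $\|u\|_{1,k}\lesssim1$. The functional $v\mapsto\E_k(A\nabla v,\nabla u)-\E_k(v,h)$ vanishes on $W_k$ and on constants. It therefore equals $(\E_k\nabla v,q)=\E_k(v,\delta_kq)$ for some $q\in\dC^n$. Testing with linear functions gives $|q|\lesssim1$. Thus, with $h'=h+\delta_kq$,
\[
\E_k(A\nabla v,\nabla u)=\E_k(v,h')\quad\mbox{for all }v\in H^1(\mu_k),\qquad\|h'\|_k\lesssim1 .
\]
Take $v=\zeta_R^2u$, where $\zeta_R=\max(-R,\min(\zeta,R))$. By \eqref{mult},
\[
\|\zeta_R^2u\|_k\le\|\zeta\,\zeta_Ru\|_k\lesssim\|\zeta_Ru\|_{1,k}\lesssim\|\zeta_R\nabla u\|_k+1 .
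\]
Hence
\[
\lambda\|\zeta_R\nabla u\|_k^2\le3\Lambda\|\zeta_R\nabla u\|_k\|u\|_k+\|h'\|_k\|\zeta_R^2u\|_k\lesssim\|\zeta_R\nabla u\|_k+1 .
\]
Letting $R\to\infty$ we get $\|\zeta\nabla u\|_k\lesssim1$. Since $\nabla w=\nabla u+e$ and $\|\zeta\|_k\lesssim1$, the lemma follows.
\end{proof}

By \eqref{etasum}, and since $\|d_{k+1}A\|_\op\le|d_{k+1}a|+|d_{k+1}K|$, the sequences
\begin{equation}\label{easy}
\eta_k(a)^2\qquad\mbox{and}\qquad\E_k\|d_{k+1}A\|_\op^2
\end{equation}
are Carleson sequences with constants $\lesssim1$. The main estimate of the paper is the following.

\begin{proposition}\label{key}
The sequence $|U_k|^2+\E_k|D_{k+1}-D_k|^2$ is a Carleson sequence with constant $\lesssim1$.
\end{proposition}
\begin{proof}
We apply Lemma \ref{riccati} to
\[
\alpha_k=U_k^*U_k+\E_k\big[(D_{k+1}-D_k)^*(D_{k+1}-D_k)\big].
\]
Fix $\tau$. Let $\Phi$ be the matrix function with columns $\nabla\f_\tau e_i$, and put $m_k=\E_k\Phi$ for $k\ge\tau$. Then $m_\tau=0$, and $\|\Phi\|_\tau\lesssim1$ by Lemma \ref{hs}. We have to show that
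\begin{equation}\label{tb}
\sum_{k\ge\tau}\E_\tau\Big(|U_k(I-m_k)|^2+|(D_{k+1}-D_k)(I-m_k)|^2\Big)\lesssim1 .
\end{equation}

Let $p\in\dC^n$. The functional $w\mapsto\E_\tau(A\Phi p,\nabla w)-\ell_p^\tau(w)$ on $H^1(\mu_\tau)$ vanishes on $W_\tau$. So it equals $(q_p,\E_\tau\nabla w)+c_p\E_\tau\overline w$ for some $q_p\in\dC^n$ and $c_p\in\dC$. Testing with linear functions of mean zero gives $|q_p|\lesssim\|\ell_p^\tau\|$. Put $J_p=A\Phi p-Kp-q_p$. By Lemma \ref{hs},
\begin{equation}\label{J}
\sum_i\|J_{e_i}\|_\tau^2\lesssim1 .
\end{equation}
In the sense of distributions $\delta_\tau J_p+\Div(ap)=c_p$. Hence, by \eqref{shift},
\[
\delta_kJ_p+\Div(ap)=c_p+(\xi_k-\xi_\tau)\cdot J_p,\quad k\ge\tau .
\]
We pair this identity with $w\in C_c^\infty$ with respect to $\mu_k$ and extend it to $w\in H^1(\mu_k)$ by density. For $w\in W_k$ the constants $q_p$ and $c_p$ drop out, and we obtain
\[
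\E_k(A\Phi p,\nabla w)=\ell_p^k(w)+\nu_p^k(w),\qquad\nu_p^k(w):=\E_k((\xi_k-\xi_\tau)\cdot J_p,w).
\]
Now $\Phi p=\nabla[\f_\tau p]_k+m_kp$. Using \eqref{split} for the vector $m_kp$, we find
\[
[\f_\tau p]_k=S_k\big(\ell^k_{(I-m_k)p}-\beta^k_{m_kp}+\nu_p^k\big).
\]
It follows that
\begin{align*}
U_k(I-m_k)p&=s_k^{-\half}[\f_\tau p]_k+R_k'p,\\
D_k(I-m_k)p&=Z_kp+R''_kp,\qquad Z_k:=\E_k[A\Phi]-(\E_kA)m_k,
\end{align*}
where $(R_k'p,R_k''p)=X_k\beta^k_{m_kp}-X_k\nu_p^k$. By Lemma \ref{layer},
\[
|R_k'|^2+|R_k''|^2\lesssim\eta_k(a)^2|m_k|^2+\sum_i\rho_k(J_{e_i})^2 .
\]
So \eqref{carl}, \eqref{easy}, \eqref{J} and Lemma \ref{noise} give
\begin{equation}\label{err}
\sum_{k\ge\tau}\E_\tau\big(|R_k'|^2+|R_k''|^2\big)\lesssim1 .
\end{equation}
Moreover, by \eqref{neg2} and \eqref{etasum},
\[
\sum_{k\ge\tau}\sum_is_k^{-1}\|[\f_\tau e_i]_k\|_\tau^2\lesssim\|\Phi\|_\tau^2\lesssim1 .
\]
This proves the part of \eqref{tb} that involves $U_k$.

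For the other part we write
\begin{gather*}
(D_{k+1}-D_k)(I-m_k)=Z_{k+1}-Z_k+R''_{k+1}-R_k''+D_{k+1}\,d_{k+1}\Phi,\\
Z_{k+1}-Z_k=d_{k+1}(A\Phi)-(\E_{k+1}A)\,d_{k+1}\Phi-(d_{k+1}A)\,m_k .
\end{gather*}
The operators $D_{k+1}$ and $\E_{k+1}A$ are uniformly bounded. The martingale differences of $\Phi$ and of $A\Phi$ are square summable in the Hilbert--Schmidt norm. The term $(d_{k+1}A)m_k$ is controlled by \eqref{carl} and \eqref{easy}, and the terms $R''$ by \eqref{err}. This proves \eqref{tb}.
\end{proof}

\section{Square roots of elliptic operators}

\begin{theorem}\label{main}
Let $\mu=e^{-V}dx$ on $\dR^n$ with $V$ smooth and $\|\nabla^2V\|_\op\le\kappa$, and let $A=A_0+aI+K$ satisfy \eqref{ell}. Then
\[
\dom L^\half=\dom L^{*\half}=H^1(\mu),
\]
and for all $f\in H^1(\mu)$
\[
C^{-1}\big(\|\nabla f\|^2+\kappa\|f\|^2\big)\le\|L^\half f\|^2+\kappa\|f\|^2\le C\big(\|\nabla f\|^2+\kappa\|f\|^2\big).
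\]
The constant $C$ depends only on $\lambda$ and $\Lambda$. In particular, for the Lebesgue measure, $\|L^\half f\|$ is comparable to $\|\nabla f\|$ uniformly in $n$.
\end{theorem}
\begin{proof}
Let $f\in H^1(\mu)$ and $p_k=\E_k\nabla f$. In this proof $\|\cdot\|$ also denotes the $L^2$ norm with respect to $\E$. Define
\[
v_k=S_k(\ell^k_{p_k}+\beta^k_{p_k}),\qquad u_k=f-[f]_k-v_k,\qquad q_k=\E_k[A\nabla u_k],
\]
and $q_{-1}=0$. Then $\nabla u_k=p_k-\nabla v_k$. By \eqref{split}, $\E_k(A\nabla u_k,\nabla w)=0$ for $w\in W_k$. Taking $w=[z]_k$ we get
\begin{equation}\label{flux}
\E(A\nabla u_k,\nabla z)=\E(q_k,\nabla z),\quad z\in H^1(\mu).
\end{equation}

By Lemma \ref{layer},
\[
s_k^{-\half}v_k=U_kp_k+r_k',\qquad q_k=(\E_kA-D_k)p_k+r_k'',
\]
where $\|r'_k\|_k+|r''_k|\lesssim\eta_k(a)|p_k|$. The operators $G_k=\E_kA-D_k$ are uniformly bounded, and
\[
G_{k+1}p_{k+1}-G_kp_k=G_{k+1}(p_{k+1}-p_k)+(d_{k+1}A)p_k-(D_{k+1}-D_k)p_k .
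\]
We apply \eqref{carl} to the martingale $p_k$ and to the Carleson sequences of \eqref{easy} and Proposition \ref{key}. We estimate $[f]_k$ by \eqref{neg2} and \eqref{etasum}. The result is
\begin{equation}\label{sum}
\sum_{k\ge0}\Big(s_k^{-1}\|f-u_k\|^2+\|q_k-q_{k-1}\|^2\Big)\lesssim\|\nabla f\|^2 .
\end{equation}

Let $h\in L^2(\mu)$ with $\|h\|\le1$, and put $z=(I+s_kL^*)^{-1}h$. Then $\|z\|+s_k^\half\|\nabla z\|+s_k\|L^*z\|\lesssim1$. By \eqref{flux},
\begin{align*}
(f-(I+s_kL)^{-1}f,h)&=s_k\,\mathfrak a[f,z]\\
&=s_k\,\E(\nabla(f-u_k),A^*\nabla z)+s_k\,\E(q_k,\nabla z).
\end{align*}
By \eqref{shift}, $\delta_k(A^*\nabla z)=L^*z+\xi_k\cdot A^*\nabla z$. Since $\xi_k$ is independent of $x$, we have $\|\xi_k\cdot A^*\nabla z\|=s_k^{-\half}\|A^*\nabla z\|$. Integration by parts with respect to $\mu_k$ therefore gives
\[
s_k|\E(\nabla(f-u_k),A^*\nabla z)|\lesssim\|f-u_k\| .
\]
The vector $q_j-q_{j-1}$ is $\cF_j$-measurable. We integrate by parts with respect to $\mu_j$ and use \eqref{mult}:
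\[
|\E(q_k,\nabla z)|\le\sum_{j=0}^k|\E(\delta_j(q_j-q_{j-1}),z)|\lesssim\sum_{j=0}^ks_j^{-\half}\|q_j-q_{j-1}\| .
\]
Consequently
\[
s_k^{-\half}\|f-(I+s_kL)^{-1}f\|\lesssim s_k^{-\half}\|f-u_k\|+\sum_{j=0}^k2^{j-k}\|q_j-q_{j-1}\| .
\]
By \eqref{sum} and Young's inequality,
\[
\sum_{k\ge0}s_k^{-1}\|f-(I+s_kL)^{-1}f\|^2\lesssim\|\nabla f\|^2 .
\]

For $s_{k+1}\le s\le s_k$ the resolvent identity gives
\[
\|f-(I+sL)^{-1}f\|\lesssim\|f-(I+s_kL)^{-1}f\| .
\]
For $s\ge s_0$ we use the bound $2\|f\|$. Hence $\cQ_L(f)\lesssim\|\nabla f\|^2+s_0^{-1}\|f\|^2$. Take $s_0=(2\kappa)^{-1}$ if $\kappa>0$, and let $s_0\to\infty$ if $\kappa=0$. The same argument applies to $A^*$. This proves \eqref{qe}, and Lemma \ref{red} completes the proof.
\end{proof}

\begin{remark}
For fixed $n$, every bounded matrix function is bounded in the Hilbert--Schmidt norm. Thus the choice $V=0$, $A_0=0$, $a=0$ recovers Theorem \ref{classic}.
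\end{remark}

\begin{corollary}\label{lip}
Let $A=A_0+aI+K$ and $A'=A_0'+a'I+K'$ satisfy \eqref{ell}, and put
\[
\varepsilon=\|A_0-A_0'\|_\op+\sup_x\big(|a-a'|+|K-K'|\big).
\]
Then
\[
\|L_A^\half f-L_{A'}^\half f\|\lesssim\varepsilon\,(\|\nabla f\|+\kappa^\half\|f\|),\quad f\in H^1(\mu).
\]
\end{corollary}
\begin{proof}
By Theorem \ref{main} we may assume that $0<\varepsilon<\lambda/4$. For $|\omega|<\lambda/(2\varepsilon)$ the matrix $A+\omega(A'-A)$ satisfies \eqref{ell} with constants $\lambda/2$ and $\Lambda+\lambda$. Let $L_\omega$ be the corresponding operator. The integrals \eqref{bal} for $L_\omega$, truncated to $[R^{-1},R]$ and applied to $f$, are holomorphic in $\omega$. By von Neumann's inequality they are bounded by an absolute multiple of $\|L_\omega^\half f\|$, and they converge to $L_\omega^\half f$ as $R\to\infty$. So $\omega\mapsto L_\omega^\half f$ is holomorphic. It is bounded by Theorem \ref{main}, and the Schwarz lemma at $\omega=1$ gives the claim.
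\end{proof}

The corollary is of interest already for real scalar coefficients, for which the operators are selfadjoint and \eqref{kato} itself is immediate.

\section{Examples}

\subsection{Operators on the Wiener space}
Let $\gamma$ be the product of standard Gaussian measures on $\dR^\dN$. Let $H^1(\gamma)$ be the completion of the polynomials in the norm $(\|f\|^2+\|\nabla f\|^2)^\half$, where $\nabla f=(\partial_jf)_{j\in\dN}$ takes values in $\ell^2$.

\begin{theorem}\label{wiener}
Let $A_0$ be a bounded operator in $\ell^2$, let $a$ be a measurable complex function on $\dR^\dN$, and let $K$ be a measurable function on $\dR^\dN$ with values in the Hilbert--Schmidt operators in $\ell^2$. Suppose that $A=A_0+aI+K$ satisfies \eqref{ell}. Let $L$ be the maximal sectorial operator in $L^2(\gamma)$ associated with the form $\int(A\nabla f,\nabla g)\,d\gamma$ on $H^1(\gamma)$. Then
\[
\dom L^\half=\dom L^{*\half}=H^1(\gamma),\qquad C^{-1}\|\nabla f\|\le\|L^\half f\|\le C\|\nabla f\|,
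\]
where $C$ depends only on $\lambda$ and $\Lambda$.
\end{theorem}
\begin{proof}
Let $\gamma_n$ be the standard Gaussian measure on $\dR^n$. Compress $A$ to $\dC^n$ and take its conditional expectation given $x_1,\dots,x_n$. The resulting matrix function satisfies \eqref{ell}. Its form is the restriction of the form of $L$ to $H^1(\gamma_n)$. Let $L_n$ be the associated operator.

Let $f$ be a polynomial. For large $n$, $(I+sL_n)^{-1}f$ is the Galerkin approximation of $(I+sL)^{-1}f$ in $H^1(\gamma_n)$. By C\'ea's lemma it converges to $(I+sL)^{-1}f$. Estimate \eqref{qe} holds for $L_n$ with $\kappa=1$, uniformly in $n$, and so Fatou's lemma gives $\cQ_L(f)\lesssim\|\nabla f\|^2+\|f\|^2$. Subtracting the mean of $f$ does not change $\cQ_L(f)$. By the Gaussian Poincar\'e inequality, $\cQ_L(f)\lesssim\|\nabla f\|^2$. This extends to $H^1(\gamma)$ by density and Fatou's lemma, and the same holds for $L^*$. The proof of Lemma \ref{red} now applies with $\kappa=0$.
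\end{proof}

Theorem \ref{wiener} covers, for instance, every bounded measurable complex scalar coefficient with $\RE a\ge\lambda$. It also covers the real nonsymmetric perturbations $A=I+K$ of the Ornstein--Uhlenbeck operator, with $K$ skew-symmetric and bounded in the Hilbert--Schmidt norm.

\subsection{Strongly anisotropic coefficients}
Every sectorial matrix with positive definite real part can be realized inside a scalar elliptic operator. Abstract counterexamples therefore limit what can hold uniformly in the dimension.

\begin{proposition}\label{counter}
There is $\Lambda<\infty$ such that no constant $C$ has the following property: $\|L_A^\half f\|\le C\|\nabla f\|$ in $L^2(\dR^n)$ for all $n$ and all smooth $A$ with $\RE A=I$ and $\|A(x)\|_\op\le\Lambda$.
\end{proposition}
\begin{proof}
Let $B$ be an $n\times n$ sectorial matrix with semi-angle $\alpha$ and positive definite real part. In a suitable orthonormal basis $B=TGT$, where $T={\rm diag}(t_1,\dots,t_n)>0$, $\RE G=I$ and $\|G\|_\op\le\Lambda:=1+\tan\alpha$. Put
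\[
U(x)={\rm diag}(e^{it_jx_j}),\qquad A=UGU^*,\qquad f_c(x)=\sum_jc_je^{it_jx_j},\quad c\in\dC^n .
\]
Then $\nabla f_c=iUTc$ and $-\Div A\nabla f_c=f_{Bc}$.

Let $\chi_\varepsilon(x)=\varepsilon^{n/2}\chi(\varepsilon x)$ with $\chi\in C_c^\infty$ and $\|\chi\|=1$. As $\varepsilon\to0$,
\[
\|\chi_\varepsilon f_c\|\to|c|,\qquad\|\nabla(\chi_\varepsilon f_c)\|\to|Tc| .
\]
For $c'=(I+sB)^{-1}c$, the difference $(I+sL_A)(\chi_\varepsilon f_{c'})-\chi_\varepsilon f_c$ tends to zero in $H^{-1}(\dR^n)$. Therefore
\[
\|\chi_\varepsilon f_c-(I+sL_A)^{-1}(\chi_\varepsilon f_c)\|\to|c-c'| .
\]
If a constant $C$ existed, \eqref{mc} and Fatou's lemma would give $|B^\half c|\le C'|Tc|$, with $C'$ independent of $B$ and $n$. The same bound would hold for $B^*$. Then every orthogonal sum of such matrices would satisfy \eqref{kato}. This contradicts McIntosh's example \cite{Mc72}, to which we may add the identity without changing the domains.
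\end{proof}

\begin{remark}
We do not know whether the Hilbert--Schmidt norm in \eqref{ell} can be replaced by a Schatten norm of order $2<p<\infty$. We also do not know whether, for $A_0=0$, a lower bound on $\nabla^2V$ suffices in Theorem \ref{main}.
\end{remark}

\end{document}
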